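\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\bS{\mathbb S}\def\g{\mathfrak g}
\def\M{\mathcal M}\def\oM{\overline{\mathcal M}{}}\def\N{\mathcal N}
\def\cS{\mathcal S}\def\V{\mathcal V}\def\F{\mathcal F}\def\K{\mathcal K}
\def\cO{\mathcal O}\def\ot{\otimes}\def\op{\oplus}\def\tp{\mathrm{top}}
\def\Perf{\mathrm{Perf}}\def\GL{\mathrm{GL}}\def\Filt{\mathrm{Filt}}
\def\gr{\mathrm{gr}}\def\ev{\mathrm{ev}}
\def\Ch{\mathsf{Ch}}\def\He{\mathsf{He}}\def\Pres{\mathsf{Pr}}
\def\Pol{\mathsf{Pol}}\def\Sh{\mathsf{Sh}}\def\Qu{\mathsf{Qu}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ses}{Ses}
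\DeclareMathOperator{\Her}{Her}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Crit}{Crit}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\re}{Re}

\title{Polarization data and Hall algebras in complex cobordism for Calabi--Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Joyce and Upmeier proved that the moduli stack of perfect complexes on a compact Calabi--Yau 3-fold has \emph{orientation data}: the determinant of the Ext complex has a square root compatible with direct sums.

We prove that the Ext complex itself can be halved in topological K-theory, compatibly with Serre duality, and with direct sums to all orders. We call such a half \emph{polarization data}. It exists for every quasi-projective Calabi--Yau 3-fold, and more generally for all spin $m$-folds and all finite type $m$-Calabi--Yau categories with $m\equiv3\bmod 4$. Its determinant is orientation data, and depends only on a theta characteristic.

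Polarization data plays the part of orientation data over the sphere spectrum. We use it to construct an associative Hall product on a sheaf of spectra refining the Donaldson--Thomas perverse sheaf. Hence every Calabi--Yau 3-fold, compact or not, has a Hall algebra in complex cobordism, and in every other complex oriented cohomology theory.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a \emph{Calabi--Yau $3$-fold}, by which we mean a smooth quasi-projective complex 3-fold with a trivialization of $K_X$. Compactly supported coherent sheaves on $X$ form an Artin stack $\M$, which is open in the higher stack $\oM$ of compactly supported perfect complexes. On $\oM\times\oM$ we have the Ext complex $D(E,F)=\RHom(E,F)$, with its Serre duality $D(E,F)\simeq D(F,E)^\vee[-3]$.

In the 3-Calabi--Yau category of a quiver with potential, the Ext complex has a natural half. If $P$ is the Ext complex of the quiver without potential, then in K-theory
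\begin{equation}\label{e:half}
D(E,F)=P(E,F)+P(F,E)^\vee[-3].
\end{equation}
No such $P$ is given for a general $X$. The \emph{orientation data} of Kontsevich and Soibelman \cite[\S5]{KS1} is a substitute for the line bundle $\det P(E,E)$. It is a square root of $\det D(E,E)$ compatible with direct sums. Joyce and Upmeier \cite[Th.s 3.6, 4.4, 4.9]{JU} constructed orientation data when $X$ is compact or has a spin compactification. Given orientation data with a further associativity property, Kinjo, Park and Safronov \cite{KPS} make the rational Donaldson--Thomas cohomology of $\M$ into an associative algebra.

Our first goal is to construct $P$ itself. Theorem \ref{t:main} shows that \eqref{e:half} always has a solution in topological K-theory, in which $P$ is a bilinear map of spectra and the equality respects Serre duality. We call this \emph{polarization data}. No compactification is needed, and the theorem holds for spin $m$-folds and $m$-Calabi--Yau categories whenever $m\equiv3\bmod4$. For $m\equiv1\bmod4$ it gives the exact obstruction, if the K-theory is finitely generated. Taking determinants recovers the existence of orientation data, with a natural choice for each theta characteristic on odd K-theory. The proof uses Real K-theory in place of the gauge theory in \cite{JU}.

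Our second goal is to show what the stronger structure is good for. Theorem \ref{t:hall} uses $P$ to build a sheaf of spectra on $\M$ and an associative Hall product on it, twisted by the Thom spectrum of $P$. As a result (Corollary \ref{c:hall}), every Calabi--Yau 3-fold has a Hall algebra in any complex oriented cohomology theory, such as complex cobordism, K-theory or elliptic cohomology.

Section \ref{s:her} sets up Hermitian forms over $KU$. The results are stated in \S\ref{s:pol}--\S\ref{s:hall}, and compared with earlier work in Remarks \ref{r:lit1} and \ref{r:lit2}. The two theorems are proved in \S\ref{s:pf1} and \S\ref{s:pf2}.

\section{Hermitian forms in topological K-theory}\label{s:her}

We work over $\C$, and use spectra and $\infty$-categories freely.

\begin{rem}\label{r:bg}
We shall need the following facts.

{\bf(a)} The \emph{topological realization} $S\mapsto S^\tp$ of Blanc \cite[\S3--\S4]{Bl} extends analytification by colimits from finite type affine schemes to stacks. It preserves finite products and satisfies \'etale descent. The stack $\Perf$ of perfect complexes, with $\op$ and $\ot$, realizes to the ring spectrum $ku$, the group completion of $\coprod_nB\GL_n(\C)$. Thus duality realizes to complex conjugation.

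A perfect complex of continuous vector bundles on a compact space $B$, with or without a pairing, is defined over a finitely generated subalgebra of $C^0(B)$. So such complexes also have classifying maps to these realizations.

{\bf(b)} For a spectrum $Y$ with an action of the group $C_2$ of order two, the \emph{transfer} $\tr:Y\to Y^{hC_2}$ is obtained by taking homotopy fixed points of the sum map $C_{2+}\wedge Y\to Y$. Let $C_2$ act on $KU$ by conjugation. By Atiyah \cite{At}, $KU^{hC_2}=KO$, the transfer is realification, and there is a fibre sequence
\begin{equation}\label{e:bott}
KO\xrightarrow{\ c\ }KU\simeq\Sigma^2KU\xrightarrow{\ \tr\ }\Sigma^2KO,
\end{equation}
where $c$ is complexification. \emph{Real periodicity} is an equivariant equivalence $(S^1\wedge S^1)\wedge KU\simeq KU$, where $C_2$ exchanges the circles.

{\bf(c)} Every invertible $KU$-module with a compatible $C_2$-action is $\Sigma^jKU$ for some $j\in\Z/8$. This is Galois descent together with $\mathrm{Pic}(KO)=\Z/8$, see \cite[\S7.1]{MS}.
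\end{rem}

\begin{dfn}
Fix an odd integer $m$, and write $V^\dagger=V^\vee[-m]$. This defines a $C_2$-action on $\Perf$, which is a module over $\Perf$ with its usual duality. Realizing and inverting the Bott element gives a $KU$-module $KU^\dagger$ with a compatible $C_2$-action, whose underlying module is $KU$.

A \emph{self-dual complex} on a stack or space $S$ is a perfect complex $C$ with a nondegenerate graded symmetric pairing $C\ot C\to\cO[-m]$. It is a homotopy fixed point of $\dagger$, so it has a classifying map $S^\tp\to\Omega^\infty(KU^\dagger)^{hC_2}$. The hyperbolic complex $V\op V^\dagger$ is classified by $\tr V$.
\end{dfn}

\begin{lem}\label{l:target}
We have $KU^\dagger\simeq\Sigma^2KU$ if $m\equiv3\bmod4$, and $KU^\dagger\simeq\Sigma^6KU$ if $m\equiv1\bmod4$. So $\pi_0(KU^\dagger)^{hC_2}$ is $0$ or $\Z/2$ respectively. In both cases it is generated by $\tr1$.
\end{lem}

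\begin{proof}
As $\dagger$ acts by $-1$ on $\pi_0=\Z$, Remark \ref{r:bg}(c) gives $j=2$ or $j=6$. Realification is onto $\pi_{-2}KO=0$ and onto $\pi_{-6}KO=\Z/2$.

Let $m=2k+1$ with $k$ odd. The obvious symmetric pairing on the complex $\C\xrightarrow{t}\C$ in degrees $k,k+1$ is then a chain map for every $t\in\C$. This self-dual complex is hyperbolic for $t=0$ and acyclic for $t=1$. Hence $\tr1=0$, and $j=2$. The other case follows, as the modules $KU^\dagger$ for $m$ and $-m$ are inverse to each other.
\end{proof}

\begin{dfn}
Let $KU\ot KU$ act on $KU^\dagger$ through $a\ot b\mapsto\bar ab$. For a $KU$-module $M$, put
\[
\Ses(M)=\mathrm{map}_{KU\ot KU}(M\ot M,KU^\dagger),\qquad\Her(M)=\pi_0\Ses(M)^{hC_2},
\]
where $C_2$ exchanges the two factors and acts on $KU^\dagger$. These are the \emph{sesquilinear} and \emph{Hermitian forms} on $M$. We have $\Ses(KU)=KU^\dagger$, and Real periodicity gives $\Ses(\Sigma M)\simeq\Ses(M)$ equivariantly.

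Let $\chi\in\Her(M)$ and $i=0,1$. Evaluating $\chi$ on pairs of elements gives a skew-symmetric form $\chi_i:\pi_iM\times\pi_iM\to\pi_{2i}KU=\Z$. Pulling $\chi$ back along a single element gives a function
\[
q_i:\pi_iM\longrightarrow\Her(\Sigma^iKU)\cong\pi_0(KU^\dagger)^{hC_2},
\]
with $q_i(x+y)=q_i(x)+q_i(y)+\tr\chi_i(x,y)$. A \emph{theta characteristic} is a function $\theta:\pi_1M\to\Z/2$ which vanishes on torsion and satisfies $\theta(x+y)\equiv\theta(x)+\theta(y)+\chi_1(x,y)$.
\end{dfn}

\section{Polarization data on algebraic moduli spaces}\label{s:pol}

\begin{dfn}\label{d:setup}
Let $m$ be odd, and let $A$ run over finite type commutative $\C$-algebras. We consider two situations.
\begin{itemize}
\item[(i)] $X$ is a smooth quasi-projective $m$-fold with a spin structure $J^{\ot2}\cong K_X$. Then $\mathcal C_A$ is the category of perfect complexes on $X\times\mathrm{Spec}\,A$ with support proper over $A$, and $D(E,F)=\RHom(E,F\ot J)$. If $X$ is Calabi--Yau we take $J=\cO_X$.
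\item[(ii)] $\mathcal C$ is a dg category of finite type with a left $m$-Calabi--Yau structure \cite{BD}. Then $\mathcal C_A$ is the category of $\mathcal C$-modules with values in perfect $A$-modules, and $D(E,F)=\RHom(E,F)$.
\end{itemize}
Write $\oM$ for the stack $A\mapsto\mathcal C_A^\simeq$. By To\"en and Vaqui\'e \cite[\S3]{TV} it is a countable union of open higher Artin substacks of finite type. So $\oM^\tp$ has the homotopy type of a countable CW complex. It is grouplike under $\op$, since $E\op E[1]$ deforms to zero. Thus it is a connective $ku$-module, and we write $M=\oM^\tp\ot_{ku}KU$. For projective $X$ we have $\pi_iM=K^{-i}_\tp(X)$ by \cite[\S4]{Bl}.

The functor $D:\mathcal C_A^{\rm op}\times\mathcal C_A\to\Perf_A$ is $\Perf_A$-bilinear and commutes with base change. Serre duality is an isomorphism $D(E,F)\simeq D(F,E)^\dagger$ of such functors, which is symmetric up to homotopy. In (i) this is clear. In (ii) the pairing is composition followed by a functional on Hochschild homology, and exchanging its arguments is a rotation for the circle action.

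These functors form a $\C$-linear stable category with duality. As $2$ is invertible, the symmetry refines to a homotopy fixed point, uniquely up to equivalence. Passing to groupoids of objects and realizing, we get the \emph{Euler form} $\chi\in\Omega^\infty\Ses(M)^{hC_2}$. Its restriction to the diagonal classifies the self-dual complex $D(E,E)$.
\end{dfn}

\begin{dfn}
A \emph{polarization} of a self-dual complex $C$ is a virtual complex vector bundle $P$ with a homotopy from $\tr P$ to the classifying map of $C$.

\emph{Polarization data} on $\oM$ is a point $P\in\Omega^\infty\Ses(M)$ with a path from $\tr P$ to $\chi$. Equivalently, it is an equivariant sesquilinear lift of $\chi:M\ot M\to KU^\dagger$ to $C_{2+}\wedge KU^\dagger$. It gives a virtual bundle $P(E,F)$ on $\oM^\tp\times\oM^\tp$, coherently additive in $E$ and $F$, and a polarization $P(E,E)$ of $D(E,E)$. It also gives a theta characteristic $\theta_P(y)=P(y,y)\bmod2$.

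Write $L=\det D$, $K=\det D(E,E)$, and $\Phi:\oM\times\oM\to\oM$ for direct sum. Serre duality gives an isomorphism $\phi:(K\boxtimes K)\ot L^2\to\Phi^*K$. As in \cite[Def.~3.4]{JU}, a square root $K^{1/2}$ is \emph{compatible with direct sums} if $\phi$ has a square root $\xi:(K^{1/2}\boxtimes K^{1/2})\ot L\to\Phi^*K^{1/2}$. We call an isomorphism class of such square roots \emph{orientation data}. For Calabi--Yau manifolds this agrees with the definition using exact triangles \cite[Prop.~4.3]{JU}.
\end{dfn}

Here is our first main result. It is proved in \S\ref{s:pf1}.

\begin{thm}\label{t:main}
Work in either situation of Definition \ref{d:setup}.
\begin{itemize}
\item[\bf(a)] If $m\equiv3\bmod4$, then polarization data exists on $\oM$. If $m\equiv1\bmod4$ and $\pi_0M,\pi_1M$ are finitely generated, then it exists if and only if $q_0,q_1$ vanish on torsion.
\item[\bf(b)] For any polarization data $P$, the line bundle $\det P(E,E)$ defines orientation data on $\oM$. Moreover every Chern class $c_i(D(E,E))$, $i>0$, is divisible by $2$.
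\item[\bf(c)] Let $m\equiv3\bmod4$. Then $P$ and $P'$ give the same orientation data if and only if $\theta_P=\theta_{P'}$ on the image of $\pi_1\oM^\tp$. If $\pi_1M$ is finitely generated, then every theta characteristic is of the form $\theta_P$. In this case each theta characteristic determines orientation data, naturally under equivalences of categories which preserve $D$ and Serre duality.
\end{itemize}
\end{thm}

\begin{rem}\label{r:lit1}
{\bf(a)} Parts (a),(b) contain the existence statements of \cite[Th.s 3.6, 4.4, 4.9]{JU}. A polarization is strictly stronger than a square root of the determinant. For example, let $\Lambda\subset\C^2\op(\C^2)^*$ be the tautological Lagrangian bundle over $\mathrm{Sp}(2)/\mathrm{SU}(2)$. The self-dual complex $\Lambda\to\C^2$ in degrees $1,2$ has trivial determinant. Its $c_2$ generates $H^4=\Z/2$, so it has no polarization.

{\bf(b)} The closest precedent for the proof is the argument of Nekrasov and Okounkov \cite[\S6]{NO}, \cite[Th.~3.5]{JU}, that a symmetric class in $H^2(B\times B,\Z)$ is even on the diagonal. Orientation data coming from a half of the Ext complex of a quiver is studied by Davison \cite{Da}. The word `polarization' is borrowed from Maulik and Okounkov \cite{MO}, and from the related obstruction in Floer homotopy theory \cite{CJS}. Quadratic refinements on K-theory, and their vanishing on torsion, occur in Moore and Witten \cite{MW}.

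{\bf(c)} We do not single out a canonical $P$, and we have not compared the particular orientation data of \cite{JU} with those in part (c). We do not know whether the condition for $m\equiv1\bmod4$ can fail for a projective $X$.
\end{rem}

\section{Calabi--Yau 3-folds and Hall algebras}\label{s:hall}

Let $X$ be a Calabi--Yau 3-fold with a projective embedding. Sheaves are hypercomplete sheaves of spectra in the analytic topology, with the six operations of \cite{Vo,HM}. We write $\bS$ for the sphere spectrum, and $\bS^V$ for the local system of spheres of a virtual vector bundle $V$.

\begin{rem}\label{r:dcrit}
We recall the geometry of $\M$.

{\bf(a)} The open substacks $\M_n$ of $n$-regular sheaves increase with $n$, exhaust $\M$, and are closed under extensions and summands. The part of $\M_n$ with a given Hilbert polynomial is $[Q/\GL_r]$. Here $Q$ is the frame bundle of $H^0(E(n))$, an open subscheme of a Quot scheme.

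{\bf(b)} The derived enhancement of $\M$ has tangent complex $D(E,E)[1]$, and a $-1$-shifted symplectic form whose pairing is Serre duality up to a constant \cite{PTVV,BD}. The form is additive under direct sums, see \cite{KPS}.

By \cite[Th.s 2.10, 3.18]{BBBJ}, a $-1$-shifted symplectic stack is covered by smooth maps from derived schemes $\boldsymbol Z$, each with a map to the derived critical locus of a function $g$. The latter map is an isomorphism on classical truncations, and the two symplectic forms agree on $\boldsymbol Z$. The functions $g$ define a d-critical structure $s$ on the stack, and so an invariant one on $Q$.

{\bf(c)} If $Q$ is locally embedded in a complex manifold $U$ with ideal $I$, then $s$ is a function modulo $I^2$, vanishing on $Q^{\rm red}$. A representative $f$ whose partial derivatives generate $I$ is a \emph{critical chart}. Each $q\in Q$ has a \emph{minimal} chart, with $\dim U=\dim T_qQ$, see \cite[\S2]{Jo}.

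{\bf(d)} For a critical chart put $A=\{\re f\ge0\}$. Let $\V_f=(\Gamma_A\bS)|_{\Crit f}$, where $\Gamma_A$ denotes sections supported in $A$. Its stalks are finite spectra, and $(\V_f\ot H\Z)[\dim U]$ is the perverse sheaf of vanishing cycles. The inclusion $A\times A'\subset\{\re(f\boxplus f')\ge0\}$ gives a \emph{Thom--Sebastiani map} $\tau:\V_f\boxtimes\V_{f'}\to\V_{f\boxplus f'}$. It is an equivalence on integral homology by Massey \cite{Ma}, and so is an equivalence.

{\bf(e)} A square root of $K$ determines a perverse sheaf $\mathcal P^\bullet$ on $\M$, by \cite[Th.~6.9]{BBDJS} and \cite[Th.~4.8]{BBBJ}. Identifying the induced square root on $Q$ with $K_U$ identifies the shifted pullback of $\mathcal P^\bullet$ with the vanishing cycles of $f$. This is compatible with isomorphisms of charts and, up to a constant sign, with $\tau$ for $f\boxplus y^2$.
\end{rem}

\begin{dfn}
Write $\Filt_k$ for the stack of sheaves with a $k$-step filtration. Let $\gr:\Filt_k\to\M^k$ give the graded pieces $E_1,\ldots,E_k$, where $E_1$ is the subsheaf, and let $\ev:\Filt_k\to\M$ give the total sheaf. A morphism $\gr^*\F\to\ev^!\F'$ is called a \emph{cohomological correspondence}. These compose over fibre products. Note that $\Filt_3$ is the composite of $\Filt_2$ with $\Filt_2\times\M$, and also with $\M\times\Filt_2$.
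\end{dfn}

Our second main result is proved in \S\ref{s:pf2}.

\begin{thm}\label{t:hall}
Let $X$ be a Calabi--Yau $3$-fold, and let $P$ be polarization data from Theorem \ref{t:main}. Then $P$ determines a sheaf of spectra $\cS$ on $\M$ and a morphism
\[
\mu:\gr^*\bigl((\cS\boxtimes\cS)\ot\bS^{P(E_1,E_2)}\bigr)\longrightarrow\ev^!\cS
\]
on $\Filt_2$, with the following properties.
\begin{itemize}
\item[\bf(a)] On any critical chart of any $Q$ above, $\cS$ is locally a suspension of $\V_f$. On each finite type open substack, $\cS\ot H\Z\simeq\mathcal P^\bullet[\rank P(E,E)]$, where $\mathcal P^\bullet$ is defined using the square root $\det P(E,E)$.
\item[\bf(b)] The adjoint $(\cS\boxtimes\cS)\ot\bS^{P(E_1,E_2)}\to\gr_*\ev^!\cS$ of $\mu$ is an equivalence.
\item[\bf(c)] The composites $\mu\circ(\mu\boxtimes1)$ and $\mu\circ(1\boxtimes\mu)$ on $\Filt_3$ are homotopic. Here both twists are identified with $\sum_{i<j}P(E_i,E_j)$ by bilinearity.
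\end{itemize}
\end{thm}

\begin{cor}\label{c:hall}
Let $R$ be a homotopy commutative ring spectrum with a complex orientation $MU\to R$. For each connected component $\M_\alpha$ of $\M$, let $r_\alpha$ be the rank of $P(E,E)$ on $\M_\alpha$, and put
\[
\mathcal H^i_\alpha(R)=\pi_{r_\alpha-i}\,\Gamma(\M_\alpha,\cS\ot R).
\]
Then $\mu$ induces associative products $\mathcal H^i_\alpha(R)\ot\mathcal H^j_\beta(R)\to\mathcal H^{i+j-\chi_0(\alpha,\beta)}_{\alpha+\beta}(R)$, natural in the oriented ring $R$. The same holds for the stack of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial.
\end{cor}

\begin{proof}
Take the external product of two classes, multiply by the Thom class of $P(E_1,E_2)$, pull back along $\gr$, and apply $\mu$. For fixed $\alpha,\beta$ the map $\ev$ is open and closed in a relative Quot scheme. So it is proper, and we can apply $\ev_*\ev^!\to\mathrm{id}$. Thom classes are multiplicative and have even degree, so associativity follows from Theorem \ref{t:hall}(c). The degree follows from taking ranks in \eqref{e:half}.
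\end{proof}

\begin{rem}\label{r:lit2}
{\bf(a)} Cohomological Hall algebras of quivers with potential are due to Kontsevich and Soibelman \cite{KS2}. Yang and Zhao \cite{YZ} construct quiver Hall algebras in oriented cohomology theories. For 3-Calabi--Yau categories, the analogue of Theorem \ref{t:hall}(b),(c) with rational coefficients is proved in \cite{KPS}, assuming strong orientation data; see also Descombes \cite{De}. We take from these two papers the definition of the product by hyperbolic localization. We have not compared their signs with ours.

{\bf(b)} Morphisms of perverse sheaves can be glued and compared locally. For sheaves of spectra all higher homotopies intervene, and this is where we need $P$ rather than $\det P$. The idea of gluing over a space of charts modulo isotopy comes from Hennion, Holstein and Robalo \cite{HHR}, who treat perverse sheaves and matrix factorizations on Deligne--Mumford stacks. Continuous families of charts were used by Kiem and Li \cite{KL}.
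\end{rem}

\section{Proof of Theorem \ref{t:main}}\label{s:pf1}

The main point is that being a transfer can be tested on homotopy groups.

\begin{prop}\label{p:transfer}
Let $M$ be any $KU$-module and $\chi\in\Her(M)$. Let $b_i$ be a $\Z$-valued bilinear form on $\pi_iM$ for $i=0,1$. Then $\chi=\tr P$ for some $P\in\pi_0\Ses(M)$ inducing $b_0,b_1$ if and only if
\begin{equation}\label{e:b}
\chi_i(x,y)=b_i(x,y)-b_i(y,x)\quad\text{and}\quad q_i(x)=\tr b_i(x,x).
\end{equation}
\end{prop}

\begin{proof}
Necessity follows from the naturality of $\tr$.

For a direct sum over an ordered set, $\Ses(\bigoplus_jM_j)$ is the product of the $\Ses(M_j)$ and of one coinduced $C_2$-spectrum for each $j<k$. The transfer of a coinduced spectrum is split surjective. So the problem can be solved on each summand separately. In particular, by Lemma \ref{l:target} and Real periodicity, \emph{every Hermitian form on a sum of copies of $\Sigma KU$ is a transfer}.

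As $\pi_*KU$ has graded global dimension one, $M\simeq M_0\op\Sigma M_1$ with $\pi_1M_i=0$. Using Real periodicity again, we may suppose that $\pi_1M=0$. The universal coefficient theorem gives $P_0\in\pi_0\Ses(M)$ inducing $b_0$. Replacing $\chi$ by $\chi-\tr P_0$, we may suppose that $b_0,\chi_0,q_0$ are all zero.

A free resolution of $\pi_0M$ gives a cofibre sequence $F_0\to M\xrightarrow{\partial}\Sigma F_1$, where $F_0,F_1$ are sums of copies of $KU$. So $M\ot M$ has an equivariant filtration with successive quotients
\[
F_0\ot F_0,\qquad C_{2+}\wedge(F_0\ot\Sigma F_1),\qquad\Sigma F_1\ot\Sigma F_1.
\]
The restriction of $\chi$ to the first has components $q_0(e_j)$ and $\chi_0(e_j,e_k)$, for a basis $e_j$ of $F_0$. So it is zero, and $\chi$ descends to the cofibre. Its restriction to the second then lies in a product of copies of $\pi_1KU=0$.

Therefore $\chi=\partial^*\chi'$ for some $\chi'\in\Her(\Sigma F_1)$, and $\chi'=\tr P'$ as above. The form $\partial^*P'$ induces zero on $\pi_0M$, because $\pi_0\Sigma F_1=0$.
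\end{proof}

\noindent{\bf Part (a).} Let $m\equiv3\bmod4$. Then the second condition in \eqref{e:b} is empty. The group $\pi_iM$ is countable, and its quotient by the radical of $\chi_i$ embeds in a product of copies of $\Z$. By Specker's theorem a countable subgroup of such a product is free. Choose an ordered basis $e_j$ of the quotient. Set $b_i(e_j,e_k)=\chi_i(e_j,e_k)$ for $j<k$, and $b_i(e_j,e_k)=0$ otherwise. Proposition \ref{p:transfer} gives $P$.

Let $m\equiv1\bmod4$. If $P$ exists, \eqref{e:b} forces $q_i$ to vanish on torsion. Conversely, if it does, then $\chi_i$ and $q_i$ descend to the free group $\pi_iM/\text{torsion}$. Define $b_i$ on a basis as before, but with $b_i(e_j,e_j)$ an integer lifting $q_i(e_j)$. Then \eqref{e:b} holds.

\medskip\noindent{\bf Part (b).} The path $\tr P\simeq\chi$ gives a bilinear identification of $D(E,F)$ with $P(E,F)+P(F,E)^\dagger$, under which Serre duality exchanges the summands. On the diagonal, the total Chern class is therefore $c(P)c(P^\vee)^{-1}\equiv1\bmod2$.

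Let $\Lambda(E,F)=\det P(E,F)$. As $m$ is odd, $\det V^\dagger\cong\det V$. So $L\cong\Lambda(E,F)\ot\Lambda(F,E)$, and $K^{1/2}=\Lambda(E,E)$ is a topological square root of $K$. Expanding $\Lambda(E\op F,E\op F)$ bilinearly gives an isomorphism $\xi$.

Now $\phi$ is obtained by expanding $\det D$ in the same way and applying Serre duality. So $\xi^2$ is homotopic to $\phi$. Sign conventions do not affect this: any two universal isomorphisms between determinant lines are homotopic, because $H^1((\Z\times BU)^k,\Z)=0$. Lifting the homotopy along $z\mapsto z^2$, we can arrange that $\xi^2=\phi$. Finally, topological and algebraic compatible square roots correspond bijectively. This is \cite[Prop.~5.12]{JU}, whose proof uses only the comparison of principal $\Z/2$-bundles on higher stacks.

\medskip\noindent{\bf Part (c).} By Lemma \ref{l:target} and Real periodicity, the fibre of $C_{2+}\wedge KU^\dagger\to KU^\dagger$ is $KU$ with conjugation. So $P$ and $P'$ differ by an equivariant form $u:M\ot M\to KU$, and $\theta_{P'}(y)-\theta_P(y)\equiv u(y,y)$.

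On the diagonal, $u$ gives a virtual real bundle $U$ on $\oM^\tp$, and the two square roots differ by $w_1(U)$. Both are compatible with direct sums, and $\oM^\tp$ is grouplike. So $w_1(U)$ is determined by its values on loops $y$ based at $0$.

The pullback of $u$ to $S^1\wedge S^1\cong\C\mathbb P^1$ is $u(y,y)$ times the Real Bott class. On the diagonal $\mathbb{RP}^1$, the Real Hopf bundle restricts to the M\"obius bundle. Hence $w_1(U)(y)\equiv u(y,y)$, which is the first claim.

If $\pi_1M$ is finitely generated, we may choose the diagonal entries of $b_1$ on a basis of $\pi_1M/\text{torsion}$ freely. This realizes every theta characteristic. An equivalence transports $P$, $\theta_P$ and $\det P$ together, which gives naturality.\qed

\section{Proof of Theorem \ref{t:hall}}\label{s:pf2}

Take $m=3$. In \S\ref{s:charts}--\S\ref{s:compare} we show that polarizations are locally the same as critical charts, up to deformation and stabilization. Constructions with charts then extend to polarizations, which exist globally by Theorem \ref{t:main}.

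Until \S\ref{s:atlas} we fix $n$. Let $\N=[Q/G]$ be a finite product of the quotient stacks in Remark \ref{r:dcrit}(a), and $\g$ the Lie algebra of $G$. Let $C$ be the sum of the self-dual complexes $D(E,E)$ of the factors. Differentiating the map to $BG$ gives $C\to\g$, which is injective on $H^0$ at each point. Its cone is the tangent complex of the derived frame bundle $\boldsymbol Q$.

\subsection{Families of critical charts}\label{s:charts}

\begin{dfn}
Consider the site of pairs $(B,O)$, where $B$ is a topological manifold with boundary and $O\subset B\times Q$ is open. A morphism is a pair of continuous maps $\beta:B\to B'$, $\gamma:B\to G$ such that $(b,q)\mapsto(\beta(b),\gamma(b)q)$ takes $O$ into $O'$. A covering is a family of open subpairs which covers $O$.

For a presheaf of spaces $F$, let $F^\natural$ be the hypersheafification of
\[
(B,O)\longmapsto\bigl|F(B\times\Delta^\bullet,O\times\Delta^\bullet)\bigr|.
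\]
Its stalk at $(b,q)$ is the realization of the simplicial space of germs along $\{(b,q)\}\times\Delta^\bullet$. The functor $\natural$ preserves finite products. It fixes hypersheaves which are \emph{homotopy invariant}, that is, unchanged by taking products with $\Delta^1$. We need two examples.
\begin{itemize}
\item $\Pol(B,O)$ is the space of polarizations of the pullback of $C$ to $O$. Its global sections are the polarizations of $C$ on $\N$.
\item $\Sh(B,O)$ consists of the sheaves on $O$ whose pullback along every morphism of the site is locally pulled back from $Q$. It is homotopy invariant by \cite[\S A.2]{Lu}. The \v Cech nerve of $(\mathrm{pt},Q)$ is $G^\bullet\times Q$, so its global sections are the sheaves on $\N$.
\end{itemize}
\end{dfn}

\begin{dfn}
Functions on families over $B$ are to be continuous and fibrewise holomorphic. On $B\times Q$ this means such functions on a local ambient manifold, modulo the ideal generated by the equations of $Q$.

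A \emph{chart} over $(B,O)$ consists of a vector bundle $W$ on $B$, a fibrewise immersion $e:O\to W$ with ideal $I$, and a germ of a function $f$ on $W$ along $e$. We require that $f\equiv s\bmod I^2$, and that the fibrewise derivatives of $f$ generate $I$. Charts and their linear isomorphisms form a presheaf of groupoids $\Ch$.

Nondegenerate quadratic bundles on $B$ form a presheaf of symmetric monoidal groupoids $\Qu$, which acts on $\Ch$ by sum. The stalks of $\Qu^\natural$ are $\coprod_kBO(k)$.
\end{dfn}

The next lemma is a version of Tougeron's implicit function theorem.

\begin{lem}\label{l:triv}
Near any $(b_0,q)$, a chart becomes independent of $b$ after a change of coordinates on $W$ depending continuously on $b$.
\end{lem}

\begin{proof}
By the inverse function theorem we may suppose that $e$ is independent of $b$. Put $g=f_{b_0}$. Then $f=g+\nabla g^t\,a\,\nabla g$ for a matrix $a(b,x)$. After subtracting $a(b_0,x)$, we may take $a$ to vanish at $b_0$.

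Write $g(x+v)=g(x)+\nabla g^tv+v^tR(x,v)v$. For small $a$, the equation $c+c^tR(x,c\nabla g)c=a$ has a holomorphic solution $c(x,a)$ with $c(x,0)=0$. The map $x\mapsto x+c\nabla g$ fixes $Q$, is the identity at $b_0$, and pulls $g$ back to $f$.
\end{proof}

It follows that $\V_f=e^*\Gamma_{\{\re f\ge0\}}\bS$ is locally pulled back from $Q$, and commutes with base change in $B$. So we have a map $\V:\Ch^\natural\to\Sh$. Through $\tau$ it is equivariant for $\Qu$, which acts on $\Sh$ by tensoring with local systems of spheres.

\subsection{Comparing charts and polarizations}\label{s:compare}

\begin{dfn}
In this definition we work with modules over the continuous functions on $O$. Let $\Omega$ be the pullback of $\Omega_Q$. Suppose that $W$ is a vector bundle on $O$, and $W^*\to\Omega$ is a surjection with kernel $\K$. A symmetric map $h:W\to W^*$ with image in $\K$ defines a class
\[
[h]\in\Tor_1(\Omega,\Omega)=\ker(\K\ot\Omega\to W^*\ot\Omega).
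\]
We have $[h]=[h']$ if and only if $h-h'$ lies in the image of $\K\ot\K$.

The pairing on $C$ gives a class of degree $-1$ in $\mathbb L_{\boldsymbol Q}\ot\mathbb L_{\boldsymbol Q}$. The map $\mathbb L_{\boldsymbol Q}\to\Omega$ takes this to a class $\kappa\in\Tor_1(\Omega,\Omega)$. A \emph{Hessian} is a triple $(W,W^*\to\Omega,h)$ such that $h$ has image $\K$ and $[h]=\kappa$.

A \emph{presentation} is a strictly self-dual complex of vector bundles
\begin{equation}\label{e:pres}
\g\longrightarrow W\xrightarrow{\ h\ }W^*\longrightarrow\g^*
\end{equation}
in degrees $0,\ldots,3$, with an equivalence to $C$ as a self-dual complex over $\g$.

Write $\He$ and $\Pres$ for the presheaves of Hessians and presentations. Scaling the differentials of \eqref{e:pres} to zero makes it hyperbolic. This defines a map $\Pres\to\Pol$, with virtual bundle $\g-W$.
\end{dfn}

\begin{lem}\label{l:hess}
Presentations and charts both determine Hessians, the latter by $h=\Hess f|_O$, once the symplectic form is scaled by a suitable constant.
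\end{lem}

\begin{proof}
For a presentation we have $\mathbb L_{\boldsymbol Q}=[\g\to W\to W^*]$, so $\mathrm{coker}\,h=\Omega$. The pairing is given by the identity tensor in $W\ot W^*$, whose image is $[h]$. The same computation on the derived critical locus of $g:U\to\C$ gives a fixed multiple of $[\Hess g]$. We scale the symplectic form to make this multiple $1$.

By Remark \ref{r:dcrit}(b), $Q\to\N$ factors locally through some $\Crit g\subset U$, and both $\kappa$ and $s$ are pulled back from there. Given a chart, extend $O\to U$ locally to $\rho:W\to U$. Naturality of $\Tor$ gives $\kappa=[\Hess(g\circ\rho)]$. As $f-g\circ\rho\in I^2$, this is $[\Hess f]$. Finally $\mathrm{coker}(\Hess f)=\Omega$, by the conormal sequence.
\end{proof}

\begin{prop}\label{p:charts}
In the $\Qu^\natural$-equivariant diagram
\begin{equation}\label{e:zig}
\Ch^\natural\longrightarrow\He^\natural\longleftarrow\Pres^\natural\longrightarrow\Pol,
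\end{equation}
the first two maps are equivalences. The third becomes an equivalence on inverting the action of $\Qu^\natural$.
\end{prop}

\begin{proof}
We compute stalks at $(b,q)$. Fix $r=\rank W$, and put $k=r-\dim T_qQ$. Let $Y$ be the space of injections $T_qQ\to\C^r$ with a nondegenerate symmetric form on the cokernel. Its homotopy quotient by $\GL_r$ is $BO(k)$.

Frame $W$. The simplicial groups of changes of frame have the homotopy type of $\GL_r$. So for the first claim it is enough to show that evaluation at $(b,q)$ is a weak equivalence from each of the three framed stalks to $Y$.

All simplicial vector spaces below are contractible, as they are modules over the contractible ring $C^0(\Delta^\bullet)$. Hence any surjection between them is a trivial Kan fibration. Fix a minimal chart $(U,g)$ at $q$.

\emph{Charts.} The condition on $e$ is that its derivative at $(b,q)$ is injective. So the simplicial set of germs $e$ is equivalent to the space of injections. Over any simplex we can choose coordinates $(x,y)\in U\times\C^k$ in which $I=(\partial g,y)$. Thus forgetting $f$ is a simplicial fibre bundle, whose fibre is a subset of $g+I^2$.

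Let $f\in g+I^2$, and let $\mathfrak m$ be the maximal ideal at a point over $(b,q)$. Modulo $\mathfrak mI$ we have $\partial_xf\equiv\partial g$, since $\Hess g$ vanishes at $q$. Also $\partial_yf$ is congruent to $(\partial_y^2f)y$ plus a combination of the $\partial g$. By Nakayama's lemma, $f$ is a chart exactly when $\partial_y^2f$ is invertible there. So the fibre is equivalent to the space of nondegenerate forms on $\C^k$, as required.

\emph{Hessians.} Argue in the same way, with $W^*\to\Omega$ in place of $e$. Over a simplex we can write $W=TU\op\C^k$, so that $\K$ is the image of $H=\Hess g\op1$. The symmetric maps of class $\kappa$ are $h=H+HaH=H(1+aH)$. Their image is $\K$ exactly when $h$ is nondegenerate on $\C^k$ at $(b,q)$, as then $1+aH$ is invertible.

\emph{Presentations.} A presentation amounts to two pieces of data. The first is an isotropic structure on the map $\g^*[-3]\to C$ dual to $C\to\g$. The second is a Lagrangian $W^*[-2]\to C'$ in the resulting reduction $C'$. Vector bundles on $O$ have no higher cohomology. So the first choice lies in a space $K(\Gamma,2)$ for a simplicial vector space $\Gamma$, and contributes nothing after realization.

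Near $(b,q)$, write $C'=[C^1\to C^2]$ with differential vanishing at $(b,q)$. The fibres of $C^1,C^2$ there are $T_qQ,T_q^*Q$. An isotropic map $W^*[-2]\to C'$ is a map $\varphi:W^*\to C^2$ and a nullhomotopy $\gamma\in S^2W$ of the zero pairing, modulo the additive group $\Hom(W^*,C^1)$.

Being Lagrangian is an open condition. At $(b,q)$ it says that $\varphi$ is onto and $\gamma$ is nondegenerate on $\ker\varphi$. The form $h$ on $W/T_qQ$ is then inverse to $\gamma|_{\ker\varphi}$, up to sign. So this stalk is also equivalent to $Y$.

\emph{Polarizations.} We have shown that the stalk of $\Pres^\natural$ is a free module of rank one over $\coprod_kBO(k)$. By Lemma \ref{l:target} and \eqref{e:bott}, the stalk of $\Pol$ is a torsor over $\Omega^\infty KO$.

The map from presentations of the zero complex to its polarizations is symmetric monoidal. So it induces a map of spectra $ko\to KO$, and we must show that this is a connective cover. Its composite with $c$ is complexification, up to sign. Since $c$ is injective on $\pi_{4j}$, the map is an isomorphism on $\pi_{4j}$ for $j\ge0$. The remaining groups are generated from $\pi_{8j}$ by $\eta$ and $\eta^2$.
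\end{proof}

The map $\V$ is equivariant for an invertible action of $\Qu$ on $\Sh$. So Proposition \ref{p:charts} extends it canonically to a map
\[
\Pol\longrightarrow\Sh,\qquad\pi\longmapsto\cS(\pi).
\]
Define $\cS$ on $\M_n$ by taking $\pi$ to be the polarization $P(E,E)$.

\begin{proof}[Proof of Theorem \ref{t:hall}{\rm(a)}]
Locally any two polarizations differ by a trivial virtual real bundle. This gives the first claim.

For the second we may work on $Q$, since $G$ is connected and so pullback of perverse sheaves is fully faithful. We compare two maps from $\Pol$ to the stack of perverse sheaves on $Q$. One is $\pi\mapsto(\cS(\pi)\ot H\Z)[\dim G-\rank\pi]$. The other takes $\pi$ to the perverse sheaf of the square root $\det\pi$.

For a chart, this square root is $\det W^*$, the canonical bundle of the chart. Its square is identified with the canonical bundle of $(Q,s)$ as in \cite{Jo,BBBJ}, up to a locally constant factor. Indeed, both identifications are given pointwise by the discriminant of $h$ on $W/T_qQ$.

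So Remark \ref{r:dcrit}(e) gives an isomorphism of the two maps on each chart. It is compatible with paths of charts by Lemma \ref{l:triv}. The target is a stack of ordinary groupoids, so we get an isomorphism on $\Ch^\natural$. Finally, $\Pol$ is the telescope of $\Ch^\natural$ under $f\mapsto f\boxplus y^2$, as one sees on stalks. Adjusting a sign at each stage, we extend the isomorphism to $\Pol$.
\end{proof}

\subsection{Gradings and the Hall product}\label{s:prod}

Split the framing spaces of the factors of $\N$ into summands. Let $T\subset G$ be the torus scaling the summands, with characters $\epsilon_i$, and let $G^T$ be its centralizer. Then $[Q^T/G^T]$ parametrizes sheaves with a direct sum decomposition. It is a union of stacks of the same kind as $\N$, and by Remark \ref{r:dcrit}(b) its d-critical structure is the restriction of $s$. On it $C$ is graded, with $D(E_i,E_j)$ of weight $\epsilon_j-\epsilon_i$. Below we allow only these weights, for $i,j$ in the same factor.

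We use the site of $[Q/G^T]$, and take germs along $Q^T$. A chart is \emph{graded} if $W$ is graded and $e,f$ are equivariant for the Lie algebra of $T$. Graded Hessians, presentations and polarizations are defined over $O\cap(B\times Q^T)$. For polarizations we replace $KU^\dagger$ by $\bigoplus_wKU^\dagger$, where $C_2$ also negates the weight $w$.

\begin{lem}\label{l:graded}
Proposition \ref{p:charts} holds with gradings.
\end{lem}

\begin{proof}
Embed $Q$ near $q\in Q^T$ equivariantly in $T_qQ$, and average a representative of $s$ over the compact torus. By the Nakayama argument above, this is an invariant minimal chart. The first three computations then apply to the invariant parts of all the vector spaces involved.

In the last computation, each pair of weights $\pm w\ne0$ adds a factor $\coprod_kB\GL_k$ to $\Qu^\natural$, namely the hyperbolic bundles $N\op N^*$. It adds a factor $\mathrm{fib}(KU\op KU\to KU)=KU$ to the fibre of $\tr$. The map between these factors classifies $\pm N$, so it is a group completion.
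\end{proof}

Let $\lambda$ be a cocharacter of $T$. Write $Q^0,Q^+$ for its fixed and attracting schemes, $i:Q^+\to Q$ for the natural map, and $G^0\subset G^+$ for its Levi and parabolic subgroups. Then
\[
[Q^0/G^0]\xleftarrow{\ \gr\ }[Q^+/G^+]\xrightarrow{\ \ev\ }\N
\]
is the correspondence of filtered sheaves with $n$-regular graded pieces of the given framing ranks, see \cite[\S4.4]{HL}. For a graded object, the superscripts $+,0,-$ denote its parts of positive, zero and negative $\lambda$-weight.

The pullback of $\ev^!\F$ to $[Q^+/G^0]$ is $i^!\F\ot\bS^{\g^-}$. The space $G^+/G^0$ is contractible, and $\lambda$ contracts $Q^+$ onto $Q^0$. So the usual contraction argument \cite[Prop.~3.7.5]{KaSc} gives
\begin{equation}\label{e:contract}
\gr_*\ev^!\F\simeq(i^!\F)|_{Q^0}\ot\bS^{\g^-}.
\end{equation}
Thus cohomological correspondences, and homotopies between them, are equivalent to their germs along $Q^0$.

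Take a graded chart $(W,e,f)$, and put $f^0=f|_{W^0}$. This is a chart for $Q^0$. Near $Q^0$ we have $Q^+=e^{-1}(W^0\op W^+)$. By invariance, $f$ is the pullback of $f^0$ on both $W^0\op W^+$ and $W^0\op W^-$. So the sets $A=\{\re f\ge0\}$ and $A^0=\{\re f^0\ge0\}$ fit into a correspondence
\begin{equation}\label{e:A}
A^0\xleftarrow{\ p\ }A^+=A^0\times W^+=A\cap(W^0\op W^+)\xrightarrow{\ i\ }A.
\end{equation}

Write $\omega$ for dualizing sheaves relative to $B$. Then $\V_f=e^*\omega_A\ot\bS^{-W}$, and
\[
p^*\omega_{A^0}\ot\bS^{W^+}\simeq\omega_{A^+}\simeq i^!\omega_A.
\]
Restrict this to critical loci using the exchange map $e^*i^!\to i^!e^*$. We obtain the germ of a cohomological correspondence
\[
\zeta_\lambda:\gr^*\bigl(\V_{f^0}\ot\bS^{\g^--W^-}\bigr)\longrightarrow\ev^!\V_f.
\]

\begin{lem}\label{l:hyp}
The restriction of $\zeta_\lambda$ to $Q^0$ is an equivalence.
\end{lem}

\begin{proof}
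This is a case of hyperbolic localization \cite{Br}; we give the Morse-theoretic argument. By base change we may take $B$ to be a point. Let $\F$ be the constant sheaf $\bS$ on $\{\re f>0\}$, extended by zero. Near $e(q)$ there is a fibre sequence $\F\to\Gamma_A\bS\to e_*\V_f$. So we must show that $\Gamma_{W^0\op W^+}\F$ has zero stalk at $e(q)$.

The sheaf $\F$ is constant along the real flow of $\lambda$, which contracts $W^+$ and expands $W^-$. Take a small closed box $N=D^0\times D^+\times D^-$ about $e(q)$, and put $N^-=D^0\times D^+\times\partial D^-$. The flow, stopped at $N^-$, retracts $N\setminus(W^0\op W^+)$ onto $N^-$. It also deforms $N$ into a decreasing family of compact sets with intersection $(D^0\times D^-)\cup N^-$. Hence
\[
\Gamma_{W^0\op W^+}(N,\F)\simeq\Gamma(D^0\times D^-,D^0\times\partial D^-;\F)\simeq\Gamma(D^0,\F)\ot\bS^{-W^-}.
\]
This vanishes for small $D^0$, since $\F$ is constructible with zero stalk at $e(q)$.
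\end{proof}

The maps $\tau$ and $\zeta$ satisfy three identities.
\begin{itemize}
\item[(A)] $\tau$ is associative and commutative. Its iterates are induced by the single inclusion $\prod_jA_j\subset\{\re\sum_jf_j\ge0\}$.
\item[(B)] $\zeta$ commutes with $\tau$. The product of the correspondences \eqref{e:A} for $f$ and $f'$ is a closed subcorrespondence of that for $f\boxplus f'$, and both resulting squares are Cartesian.
\item[(C)] $\zeta$ is transitive under refinement of filtrations. The correspondence \eqref{e:A} for a refinement is the composite of those for its two stages.
\end{itemize}
Each identity comes from applying the six operations to a strictly commutative diagram of spaces over $B$. The diagram is natural in the charts and compatible with products of charts. So each is an identity between $\Qu$-equivariant maps from presheaves of graded charts to homotopy invariant sheaves of diagrams in $\Sh$. The action on the targets is invertible, by Lemma \ref{l:hyp} applied to quadratic forms.

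Moreover, the maps in \eqref{e:zig} commute with products, with taking the part of $\lambda$-weight zero, and with coarsening the grading. (For the last, restrict Hessians and presentations from the larger fixed locus to $Q^T$. This does not alter the stalks computed above.) By Lemma \ref{l:graded} and \eqref{e:contract}, we therefore obtain
\[
\tau:\cS(\pi)\boxtimes\cS(\pi')\simeq\cS(\pi\boxplus\pi'),\qquad
\zeta_\lambda:\gr^*\bigl(\cS(\pi^0)\ot\bS^{\pi^-}\bigr)\to\ev^!\cS(\pi).
\]
Here $\zeta_\lambda$ is defined for any polarization $\pi$ with a grading along the fixed locus, and its adjoint is an equivalence. Both maps are natural in the polarizations, and satisfy (A)--(C).

\begin{proof}[Proof of Theorem \ref{t:hall}{\rm(b),(c)} on $\M_n$]
For a finite set $S$, apply the polarization data to each summand of $M^S\ot M^S=\bigoplus_{i,j\in S}M\ot M$. This gives a graded polarization $\pi_S=\sum_{i,j}P(E_i,E_j)$ of $\bigoplus_{i,j}D(E_i,E_j)$ on $\M_n^S$.

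The lift of $\chi$ is a map of spectra, so this construction is functorial for surjections $S\to S'$. That is, coarsening the grading of $\pi_S$ gives the pullback of $\pi_{S'}$ under direct sum, compatibly with composition of surjections. The part of $\pi_S$ of weight zero for the coarser grading is the external sum of the polarizations attached to the fibres of $S\to S'$.

For $S=\{1,2\}$, this grades the restriction of $\pi=P(E,E)$ to $\M_n^2$. It has $\pi^0=\pi\boxplus\pi$ and $\pi^-=P(E_1,E_2)$. Define $\mu=\zeta_{1|2}\circ\tau$, where the subscript records the filtration. Then (b) holds.

For (c), it is enough by \eqref{e:contract} to compare germs along $\M_n^3$. By functoriality, all the polarizations and identifications in the two composites are obtained there from the one graded polarization $\pi_{\{1,2,3\}}$. Omitting twists, (B) and then (A),(C) give
\begin{align*}
\mu\circ(\mu\boxtimes1)&=\zeta_{12|3}\circ\tau\circ(\zeta_{1|2}\boxtimes1)\circ(\tau\boxtimes1)\\
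&\simeq\zeta_{12|3}\circ\zeta_{1|2}\circ\tau\circ(\tau\boxtimes1)\simeq\zeta_{1|2|3}\circ\tau_{123}.
\end{align*}
In the same way $\mu\circ(1\boxtimes\mu)\simeq\zeta_{1|2|3}\circ\tau_{123}$.
\end{proof}

\subsection{Changing the atlas}\label{s:atlas}

It remains to glue over $n$. On $\M_n$, let $Q'\to Q$ be the frame bundle of $V=H^0(E(n+1))$, with group $G'=\GL_l$. Everything above applies equally to the presentation $[Q'/G\times G']$. We claim that it gives an equivalent result.

Add to a chart for $Q$ a vector bundle $V_0$ on $B$ and an isomorphism of $V|_O$ with the pullback of $V_0$, equivariant in the graded case. Add to a Hessian a connection on $V$, and to a presentation a connection on $V$ over $\boldsymbol Q$, both with continuous coefficients. These extra choices have contractible stalks after applying $\natural$, so they leave \eqref{e:zig} unchanged.

With these choices, a chart for $Q$ determines a chart for $Q'$. It has $W'=W\op\Hom(\C^l,V_0)$, and $f'$ is the pullback of $f$. On presentations this adds the acyclic complex $\g'\xrightarrow{\sim}\Hom(\C^l,V_0)$ and its dual. So the induced polarizations of $C$ are canonically the same.

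On the open set of frames, the sets $A'$, $A'^+$, $A'^0$ are principal bundles over $A$, $A^+$, $A^0$, for the groups $G'$, $G'^+$, $G'^0$. So on quotient stacks, \eqref{e:A} is the same correspondence for the two charts. This identifies their sheaves $\V$, their maps $\tau,\zeta$, and their homotopies (A)--(C), compatibly with products. By Lemma \ref{l:graded} the identification extends to polarizations, which proves the claim.

The same argument compares $Q'$ with the atlas of $\M_{n+1}$. Hence the triple consisting of $\cS$, $\mu$ and the homotopy in (c) for $\M_{n+1}$ restricts to a triple equivalent to that for $\M_n$. The open substacks $\M_n$ and $\gr^{-1}(\M_n^k)$ exhaust $\M$ and $\Filt_k$. Gluing along an increasing sequence needs no further compatibility, and (a),(b) can be checked on each $\M_n$. This completes the proof of Theorem \ref{t:hall}.\qed

\end{document}
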